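\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ms}{ss}

\begin{document}
\title[The Dirichlet problem with arbitrary phase]{The Dirichlet problem for special Lagrangian submanifolds with arbitrary phase}
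\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet problem for the special Lagrangian equation on a uniformly convex domain is solved by a volume minimizing multi-valued gradient graph, in every dimension and for every phase. On a general domain such a solution exists whenever there are a subsolution and a supersolution.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Dirichlet problem for the special Lagrangian equation
\begin{equation}\label{s}
\vartheta(D^2u)=\sum_{i=1}^n\arctan\lambda_i=\Theta\ \text{ in }\Omega,\qquad u=\phi\ \text{ on }\partial\Omega,
\end{equation}
for all constant phases $|\Theta|<n\frac\pi2$. The $\lambda_i$ are the eigenvalues of $D^2u$. Harvey-Lawson \cite{HL} introduced the equation in order to produce volume minimizing submanifolds: the gradient graph of a solution is calibrated by $\Re(e^{-i\Theta}dz_1\wedge\dots\wedge dz_n)$. The boundary condition places the boundary of this graph on the Lagrangian cylinder
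\[
N_\phi=\{(x,y):\ x\in\partial\Omega,\ \ y\cdot v=D_v\phi(x)\text{ for all }v\in T_x\partial\Omega\}.
\]

For $|\Theta|\ge(n-2)\frac\pi2$ the level set of $\vartheta$ is convex \cite{Y} and Hessian estimates are available. Below this critical phase the estimates fail, and the gradient graph of the viscosity solution need not even be minimal \cite{MS}. So the equation does not decide whether $N_\phi$ is spanned by a special Lagrangian submanifold of phase $\Theta$. We show that it always is, once the graph is allowed to fold.

A \emph{special Lagrangian cycle of phase $\Theta$} in an open set $U\subset\C^n$ is a locally integer rectifiable $n$-current without boundary in $U$ that is calibrated by the above form. It minimizes volume locally. By Almgren's theorem \cite{A} it is an analytic submanifold outside a closed set of dimension at most $n-2$. We prove the following two theorems.

\begin{theorem}\label{main1}
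Let $\Omega\subset\R^n$, $n\ge2$, be smooth, bounded and uniformly convex. Let $\phi\in C^\infty(\partial\Omega)$ and $|\Theta|<n\frac\pi2$. Then there is a special Lagrangian cycle $T$ of phase $\Theta$ in $\Omega\times\R^n$ with the following properties.
\begin{enumerate}
\item The support of $T$ is bounded, and its limit points over $\partial\Omega$ lie in $N_\phi$.
\item The projection $(x,y)\mapsto x$ maps $T$ onto $\Omega$ with degree one.
\item Near each point of $\Omega$ outside a relatively closed null set, $T$ is a finite sum of gradient graphs of analytic functions $u_k$, with multiplicities $m_k\ge1$. They satisfy
\[
\vartheta(D^2u_k)=\Theta+d_k\pi,\qquad d_k\in\Z,\qquad \sum_k(-1)^{d_k}m_k=1,
\]
and $d_k=0$ for at least one $k$.
\end{enumerate}
\end{theorem}

Convexity is needed only to provide barriers and to keep $T$ over $\Omega$. The general statement is a method of subsolutions and supersolutions.

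\begin{theorem}\label{main2}
Let $\Omega\subset\R^n$, $n\geq 2$, be a smooth bounded domain. Suppose that $\underline u,\overline u\in C^\infty(\overline\Omega)$ agree on $\partial\Omega$ and satisfy $\vartheta(D^2\underline u)\ge\Theta\ge\vartheta(D^2\overline u)$. Put
\[
N=\{(x,y):\ x\in\partial\Omega,\ y\text{ lies on the segment from }D\underline u(x)\text{ to }D\overline u(x)\}.
\]
Then there is a special Lagrangian cycle $T$ of phase $\Theta$ in $\C^n\setminus N$, supported in the convex hull of $N$, whose projection has degree one over $\Omega$ and degree zero over $\R^n\setminus\overline\Omega$. It has property (3) of Theorem \ref{main1}.
\end{theorem}

\begin{remark}
The calibration sees $\Theta$ only modulo $2\pi$. The last assertion in (3) fixes the real number $\Theta$: over almost every point of $\Omega$, some sheet of $T$ solves the equation in \eqref{s} itself. Across a fold one eigenvalue passes through infinity, which accounts for the integers $d_k$.
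\end{remark}

\begin{remark}
We do not prove uniqueness, regularity at the boundary, or finiteness of the mass up to the boundary. We also leave open the case of a variable phase.
\end{remark}

Classical solutions of \eqref{s} were obtained by Caffarelli-Nirenberg-Spruck \cite{CNS} for the outermost branches of the equation, and by Collins-Picard-Wu \cite{CPW} for supercritical phases when a subsolution exists. Interior Hessian estimates at critical and supercritical phase in all dimensions are due to Wang-Yuan \cite{WY14}, and Bhattacharya \cite{B} obtained them for variable supercritical phases. For every phase, Harvey-Lawson \cite{HL09} found a unique continuous viscosity solution. At subcritical phases, singular solutions were constructed by Nadirashvili-Vl\u adu\c t \cite{NV} and Wang-Yuan \cite{WY13}. Mooney-Savin \cite{MS} constructed solutions that are not $C^1$ and whose gradient graphs are not minimal, and Fan-Li-Wang \cite{FLW} recently showed that interior gradient estimates fail. On the geometric side, Joyce \cite{J05} solved a Dirichlet problem for $U(1)$-invariant special Lagrangians in $\C^3$. Schoen-Wolfson \cite{SW} minimized area among Lagrangian surfaces, but their minimizers need not be minimal. Thomas-Yau \cite{TY} and Joyce \cite{J15} conjectured that the existence of special Lagrangians is governed by a stability condition, and Li \cite{Li} proposed a variational program based on Solomon's functional \cite{So}. To our knowledge, Theorems \ref{main1} and \ref{main2} are the first existence results for this boundary problem in dimension $n\ge3$ that assume no symmetry, no smallness, and no concavity of the equation.

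The proof follows the philosophy of Thomas-Yau, without a flow. We regard the region between the graphs of $\underline u$ and $\overline u$ as a sheaf, and we cut it in two by a Harder-Narasimhan truncation at the phase $\Theta$. The cut is the solution. To define the truncation, we sample the sheaf on a grid of mesh $h$ in each coordinate plane of $\C^n$. This gives a problem of finite dimensional linear algebra, which carries a stability condition. A summation by parts bounds the mass of the slices of a semistable object by its central charge. This slice inequality is independent of $h$ and takes the place of the Hessian estimate. As $h\to0$, the resulting phases become almost invariant under small Hamiltonian deformations. Deforming the cut then shows that it has finite measure, that it carries an integer multiplicity, and that it is calibrated.

Several ingredients are borrowed. The stability condition in one variable is modeled on Thomas \cite{Th}. Its products and the slice inequality are adapted from Liu's stability conditions on the product of a variety with a curve \cite{Liu}, which rest on \cite{AP,P}. The idea of encoding metric data by modules over a valuation ring belongs to the program of Haiden-Katzarkov-Kontsevich-Pandit; see \cite{HKKP}. The sheaf theory is that of Kashiwara-Schapira \cite{KS}, Tamarkin \cite{Ta} and Guillermou-Kashiwara-Schapira \cite{GKS}, and Lemma \ref{cubes} is in the spirit of Guillermou-Viterbo \cite{GV}.

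Section two collects the facts about sheaves and barcodes that we use. Section three proves the slice inequality. In section four we pass to the limit $h\to0$. In section five we construct the current, and section six proves the two theorems.

\section{Preliminaries}

\subsection{Notations}
We write $z=x+iy\in\C^n$, $\omega=\sum dx_j\wedge dy_j$, $dz=dz_1\wedge\dots\wedge dz_n$, and $dx=dx_1\wedge\dots\wedge dx_n$. An $n$-form $\beta$ is primitive if $\omega\wedge\beta=0$. The forms $g^*dx$ with $g\in U(n)$ span the constant primitive forms. By analyticity, so do those with $g$ in any subset of positive measure. The coefficient field is $k=\Z/2$, and derived categories carry their usual enhancements.

\subsection{Sheaves and generating functions}
We refer to \cite{KS,Ta,GS} for this subsection. A \emph{sheaf over $\R^n$} means an object of Tamarkin's category: a complex $F$ of sheaves of $k$-vector spaces on $\R^n_x\times\R_t$ that is unchanged by convolution in $t$ with $k_{[0,\infty)}$. Its stalk $F_x$ is a sheaf over a point. We write $F(g)$ for $F$ moved up by a function $g(x)$. For constants $c\ge0$ there are natural morphisms
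\[
q^c:F\to F(c).
\]
Two sheaves are \emph{$\delta$-close} if there are morphisms $F\to F'(\delta)$ and $F'\to F(\delta)$ whose two compositions are $q^{2\delta}$. In what follows there is no need to distinguish sheaves that are $\delta$-close for every $\delta>0$.

The basic examples are the constant sheaf $k_u$ on $\{t\ge u(x)\}$, and the \emph{slab} $[u,v)$, which is the constant sheaf on $\{u\le t<v\}$. There is a nonzero morphism $k_u\to k_v$ exactly when $u\le v$. It is unique, and its fiber is $[u,v)$.

Let $\ms(F)\subset\C^n$ be the closure of the set of points $(x,-\xi/\nu)$, where $(x,t;\xi,\nu)$ is in the microsupport of $F$ and $\nu>0$. Thus $\ms(k_u)$ is the graph of $Du$. We call $F$ \emph{$R$-bounded} if its microsupport lies in $\{|x_j|\le R,\ |\xi_j|\le R\nu\text{ for all }j\}$ and $q^c=0$ for some $c$. For a continuous function $f$, let $F\langle f\rangle$ be the sheaf over a point whose value at $t$ is $R\Gamma(\{t'<f+t\},F)$. If $f$ is a function of one variable $x_j$, the same notation denotes the corresponding sheaf over the remaining variables. We use four standard facts.

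\begin{itemize}
\item[(F1)] If $F$ is $R$-bounded, then $F\langle-R|x_j-a|\rangle$ is the restriction of $F$ to $x_j=a$. Over a closed cube of side $r$, $F$ is $nRr$-close to the constant family given by any one of its stalks there. This is the microlocal cut-off lemma \cite[\S3.5, Proposition 5.2.3]{KS}.
\item[(F2)] Let $f_0\le f_1$ be $C^1$, and suppose that $F$ is bounded or $f_1-f_0$ has compact support. If the gradient graphs of $(1-s)f_0+sf_1$, $0\le s\le1$, miss $\ms(F)$ over $\spt(f_1-f_0)$, then $F\langle f_1\rangle\to F\langle f_0\rangle$ is an isomorphism. This is the microlocal Morse lemma \cite[Propositions 2.7.2, 5.4.17]{KS}.
\item[(F3)] For a function $G(x',x)$, let $\cK_G$ be the convolution with the kernel $k_G$. For bounded $F$ we have $(\cK_GF)_{x'}=F\langle-G(x',\cdot)\rangle$. The Fourier transform $\cF=\cK_{-x'\cdot x}$ is an equivalence with inverse $\cK_{x'\cdot x}[n]$. It acts on $\ms$ by $z\mapsto-iz$.
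\item[(F4)] Let $G(w,v_+,v_-)$ be uniformly convex in $v_+$ and uniformly concave in $v_-$. The direct image of $k_G$ with compact supports in $(v_+,v_-)$ is $k_{g}[-\dim v_-]$, where $g(w)$ is the critical value. This follows by computing the cohomology of convex sets and of their complements.
\end{itemize}

Call a smooth function $S(x',y)$ \emph{small} if $\|D^2S\|_\infty$ is sufficiently small. It generates a symplectic diffeomorphism and a functor,
\[
\Psi_S(x'+S_y,\,y)=(x',\,y+S_{x'}),\qquad \Phi_S=\cK_{x'\cdot y+S}[n]\circ\cF .
\]
The functor $\Phi_S$ preserves boundedness and acts on $\ms$ by $\Psi_S$. If $S=g(x')$, then $\Phi_SF=F(g)$. By (F4), $\Phi_S\Phi_{S'}=\Phi_{S*S'}$, where $S*S'$ generates $\Psi_S\Psi_{S'}$. For $S_1\le S_2$ there is a triangle
\begin{equation}\label{slab}
C_{S_1,S_2}F\to\Phi_{S_1}F\to\Phi_{S_2}F,
\end{equation}
in which $C_{S_1,S_2}$ is defined by the slab between the two kernels. We call $C_{S_1,S_2}F$ a \emph{slab of $F$}. Nonzero morphisms between these kernels are unique. Hence composition with $\Phi_S$ on either side takes \eqref{slab} to a triangle of the same kind. By (F2), $C_{S_1,S_2}F=0$ if $S_1,S_2$ have compact support disjoint from $\ms(F)$.

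For bounded $F$ and a function $\psi(y)$, put $V(\psi)=(\cF F)\langle-\psi\rangle[n]$. For $\psi\le\psi'$, let $V(\psi,\psi')$ be the fiber of $V(\psi)\to V(\psi')$. Then
\begin{equation}\label{stalk}
(\Phi_SF)_{x'}=V\big(x'\cdot y+S(x',y)\big).
\end{equation}

\subsection{Families and barcodes}
The mesh $h$ ranges over $\{1,\frac12,\frac13,\dots\}$. We fix a nonprincipal ultrafilter on this set. Limits as $h\to0$, and statements about small $h$, refer to it. A family $F=(F_h)$ of sheaves is \emph{negligible} if $q^{\delta_h}=0$ on $F_h$ for some $\delta_h\to0$. We work in the triangulated quotient by negligible families. A morphism there is a family $F_h\to F'_h(\delta_h)$ with $\delta_h\to0$, and it is zero if it is killed by some $q^{o(1)}$. Isomorphic families are those that are $o(1)$-close. A single sheaf is regarded as a constant family.

A \emph{bar} of degree $d$ and length $b-a$ is the sheaf $k_{[a,b)}[-d]$ over a point. A family $V$ over a point is \emph{tame} if, for each $\delta>0$ and small $h$, $V_h$ is $\delta$-close to a sum of at most $C_\delta$ bars, with lengths and degrees bounded independently of $\delta\leq 1$ and $h$. It is enough that $q^\delta$ factor through such a sum, since the image of $q^\delta$ on cohomology then has at most $C_\delta$ bars. The stability theorem \cite{BL} says that the bars of two $\delta$-close sums can be matched, leaving out only bars of length at most $2\delta$, so that degrees agree and endpoints move by at most $\delta$. So a tame family has a limiting list of bars, each with a degree $d$ and a length $\lambda>0$. Only finitely many are longer than any given $\delta$. We put
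\[
\#V=\text{number of bars},\qquad |V|=\sum\lambda,\qquad e(V)=\sum(-1)^d\lambda\quad\text{if }|V|<\infty .
\]

Let $\cC$ be the category of families that are $R$-bounded and killed by $q^c$, with $R,c$ independent of $h$, and whose stalks are tame uniformly in $x$. For $F\in\cC$ put $|F|=\int|F_x|\,dx$, and $e(F)=\int e(F_x)\,dx$ if $|F|<\infty$.

\begin{lemma}\label{cubes}
\begin{enumerate}
\item Let $F_1\to F\to F_2$ be a triangle. If $q^\delta$ on $F_i$ factors through $X_i$, then $q^{4\delta}$ on $F$ factors through an extension of translates of $X_1$ and $X_2$. If $X_1=X_2=0$, then $q^{2\delta}=0$ on $F$.
\item For $r>0$, an $R$-bounded sheaf $F$ is an extension of $n+1$ sheaves, each $nRr$-close to a sum of at most $C(R,r)$ sheaves $k_Q\boxtimes F_{x_Q}[-d]$. Here $Q\ni x_Q$ is a closed cube of side $r$ and dimension $n-d$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), write $q^\delta=b_ia_i$ and let $w:F_2\to F_1[1]$ be the connecting map. Let $X$ be the fiber of $a_1wb_2$. The pairs $(q^\delta a_1,a_2)$ and $(b_1,q^\delta b_2)$ extend to maps $F\to X\to F(2\delta)$. The composition $f$ induces $q^{2\delta}$ on $F_1$ and $F_2$, so $(f-q^{2\delta})^2=0$. Hence $q^{4\delta}$ factors through $f$. The last assertion follows from the long exact sequence. For (2), resolve the constant sheaf by the closed faces of a cubical grid and use (F1).
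\end{proof}

It follows that $\cC$ is triangulated, that $F\langle f\rangle$ is tame for $F\in\cC$, and that $\cF$ and $\Phi_S$ preserve $\cC$. It also follows that
\begin{equation}\label{long}
q^c\ne0\text{ on }F\in\cC\quad\Longrightarrow\quad\text{some }F_x\text{ has a bar of length at least }\tfrac c{n+2}.
\end{equation}
In particular $|F|=0$ implies $F=0$.

\begin{lemma}\label{bars}
In a triangle of tame families, $|\cdot|$ and $\#$ are subadditive. If the three total lengths are finite, $e$ is additive. Moreover $|\Cone(q^\delta:V\to V(\delta))|=2\sum\min(\lambda,\delta)$.
\end{lemma}
\begin{proof}
The functor $V\mapsto\varinjlim_{s\downarrow t}\prod_h\bigoplus_{j\in\Z}H^d(V_h)_{s+j}$, where $\prod_h$ is the ultraproduct, takes triangles to long exact sequences. The integral of its dimension over $0\le t\le1$ is the total length in degree $d$. This proves the claims for $|\cdot|$ and $e$. The fiber of $q^\delta$ on a bar $[a,a+\lambda)$ of degree $d$ consists of two bars of length $\min(\lambda,\delta)$. They have degrees $d$ and $d+1$, and left endpoints $a$ and $a+\max(\lambda,\delta)$. This gives the formula. Dividing it by $2\delta$ and letting $\delta\to0$ gives the claim for $\#$.
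\end{proof}

\section{The slice inequality}

We measure phases in radians. A stability condition \cite{Br} on a triangulated category consists of an additive charge $Z$ and subcategories $\cP(\theta)$ of semistable objects. One requires $\cP(\theta+\pi)=\cP(\theta)[1]$, that $Z\in e^{i\theta}\R_{>0}$ on nonzero objects of $\cP(\theta)$, that there be no morphisms from a higher phase to a lower one, and that each object have a finite filtration with semistable factors of decreasing phases. The filtration gives functorial triangles $\tau_{>\theta}E\to E\to\tau_{\le\theta}E$. The mass $M(E)$ is the sum of $|Z|$ over the factors. It is subadditive in triangles \cite[Proposition 3.3]{I}.

We use Bridgeland's deformation theorem \cite[Theorem 7.1, Lemma 6.4]{Br}. Suppose that the masses of nonzero objects are bounded below, that $\eta<\pi/8$, and that $|\widetilde Z-Z|<\sin\eta\,|Z|$ on semistable objects. Then there is a unique stability condition with charge $\widetilde Z$ for which the extreme phases of all objects move by less than $\eta$.

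Fix $\eps>0$ and positive integers $p_1,\dots,p_n$. Let $\Pi$ be the set of pairs $(m,t)$ with $m_j\in\{0,\dots,p_j\}$ and $t\in\eps\Z$, ordered by
\[
(m,t)\le(m',t')\iff t'-t\ge\eps\sum_j(m_j-m_j')_+ .
\]
Let $\cD$ be the derived category of contravariant representations of $\Pi$, restricted to complexes with finite dimensional total cohomology. It has translations and morphisms $q^c$ for $c\in\eps\Z_{\ge0}$. For fixed $m$, the complex $E_m$ is a finite sum of discrete bars, with total length $|E_m|$ and signed length $e(E_m)$. Given weights $\zeta^j_i\in\C$, $0\le i\le p_j$, we put
\[
Z(E)=\sum_me(E_m)\,\zeta^1_{m_1}\cdots\zeta^n_{m_n}.
\]

Now single out one variable $j$, and write $\zeta_i=\zeta_i^j$. Primes refer to the same objects in the other $n-1$ variables. The \emph{slice} $E_i\in\cD'$ is the restriction of $E$ to the \emph{vertex} $m_j=i$. Suppose that $\cD'$ has a translation invariant stability condition. Then its truncations can be applied to all slices at once. Indeed, $E\mapsto(E_i)_i$ is monadic, and the monad is a finite sum of translations, which is exact for these truncations. Thus
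\[
\cB_\theta=\{E:\ E_i\in\cP'(\theta-\tfrac\pi2,\theta+\tfrac\pi2]\text{ for all }i\}
\]
is the heart of a bounded t-structure. Its objects are collections $(E_i)$ with maps $E_i\to E_{i-1}$ and $E_{i-1}\to E_i(\eps)$ whose two compositions are $q^\eps$. Since $q^\eps$ is nilpotent, each object is a finite extension of objects supported at single vertices. We put $\deg_\theta E=\Im(e^{-i\theta}Z(E))$.

\begin{proposition}\label{prod}
There is a continuous family of translation invariant stability conditions on $\cD$ with charge $Z$, defined for all weights with positive real parts, such that the following holds for each $j$.
\begin{enumerate}
\item If $E$ is supported at the vertex $i$ and $E_i\in\cP'(\varphi)$, then $E\in\cP(\varphi+\arg\zeta_i)$.
\item The heart $\cP(\theta,\theta+\pi]$ is the tilt of $\cB_\theta$ at the torsion pair $\big(\cB_\theta\cap\cP(>\theta),\ \cB_\theta\cap\cP(\le\theta)\big)$.
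\item $\cP(\theta)$ consists of the $E\in\cB_\theta$ with $\deg_\theta E=0$ whose subobjects all have $\deg_\theta\le0$.
\item For every $E$,
\begin{equation}\label{slice}
\sum_i\Re\zeta_i\;M'(E_i)\le M(E).
\end{equation}
\end{enumerate}
Consequently
\begin{equation}\label{slices}
\sum_m|E_m|\prod_j\Re\zeta^j_{m_j}\le M(E).
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $n$. For $n=0$, and in general for real weights, we let $\cP(0)$ be the category of representations itself.
\begin{itemize}
\item[Step 1.] Suppose that a stability condition with charge $Z$ satisfies
\begin{equation}\label{weak}
\cB_\theta\subset\cP(\theta-\pi,\theta+\pi)\quad\text{for all }\theta .
\end{equation}
Then (2) holds by \cite[Lemma 1.1.2]{P}. Nonzero torsion objects have positive degree, and torsion free objects have nonpositive degree. An object $E\in\cP(\theta)$ has $\cB_\theta$-cohomology only in degrees $0$ and $1$. The map $E\to H^1(E)[-1]$ vanishes, since the target has phases below $\theta$. So $E\in\cB_\theta$, and (3) follows. Applying (3) with $\theta=\varphi+\arg\zeta_i$ gives (1). Conversely, (1) implies \eqref{weak}.

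\item[Step 2.] We deduce \eqref{slice}. By subadditivity we may assume that $E\in\cP(\theta)$. The Harder-Narasimhan filtrations of the slices form a filtration of $E$ in $\cB_\theta$. Let $E^\varphi$ be the factor whose slices have phase $\theta+\varphi$, and write
\[
e^{-i\theta}Z(E^\varphi)=a_\varphi+id_\varphi=e^{i\varphi}\sum_i\zeta_iM'(E_i^\varphi).
\]
By (3), $\sum_{\varphi\ge\varphi_0}d_\varphi\le0$ for all $\varphi_0$, and $\sum d_\varphi=0$. In particular $\varphi=\frac\pi2$ does not occur. Since $\tan$ is increasing, summation by parts gives $\sum d_\varphi\tan\varphi\le0$. Therefore
\[
\sum_i\Re\zeta_i\,M'(E_i)\le\sum_\varphi\frac1{\cos\varphi}\sum_i\Re\zeta_i\,M'(E_i^\varphi)
=\sum_\varphi(a_\varphi+d_\varphi\tan\varphi)\le|Z(E)| .
\]
Induction gives \eqref{slices}.

\item[Step 3.] Let the weights vary in a compact set, and suppose that (1) holds at one point of it for every $j$. By \eqref{slices}, semistable objects satisfy $\dim H^*(E)\le C|Z(E)|$. So the deformation theorem applies on a neighborhood of uniform size. An object supported at the vertex $i$, whose slice has new phases in $(\theta-\frac\pi2,\theta+\frac\pi2]$, has new phases close to that interval shifted by $\arg\zeta_i$. Since $|\arg\zeta_i|$ stays away from $\frac\pi2$, \eqref{weak} holds on a smaller neighborhood of uniform size. By Steps 1 and 2, so do (1)--(4). Hence the stability condition continues along every path of weights. The space of weights is convex, so we get a single continuous family. Translation invariance follows from the uniqueness of deformations.\qedhere
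\end{itemize}
\end{proof}

\begin{remark}\label{rem}
We note three consequences.

(a) By Step 1, the stability condition is determined by property (1) for a single $j$.

(b) By (2) and (3), truncation preserves the vanishing of a slice. If all slices from some vertex onward vanish, the vertices after it can be deleted without affecting semistability. The same holds at the other end.

(c) Rotating the weights of one variable by a small angle rotates all phases by that angle. So the stability condition is also defined when $|\arg\zeta_i-\alpha|<\frac\pi2$ for a given real $\alpha$. Then \eqref{slice} holds with $\Re(e^{-i\alpha}\zeta_i)$, and slices of objects of $\cP(a,b]$ lie in $\cP'(a-\alpha-\frac\pi2,\,b-\alpha+\frac\pi2]$. If $\arg\zeta_i\in(-\frac\pi2,\frac\pi2]$, then (1), (2) and (4) remain true as stated, by letting $\alpha\downarrow0$ in (1) and (4).
\end{remark}

\begin{lemma}\label{string}
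Let $\arg\zeta_i\in(-\frac\pi2,\frac\pi2]$. Let $E$ be supported on an interval of vertices, with $E_i\in\cP'(\varphi)$ of mass $\mu$. Suppose that between consecutive vertices of the interval one of the two maps is an isomorphism. Let $J$ range over the subsets of the interval that are closed under these arrows. If $|\theta-\varphi|<\frac\pi2$, every subobject $I$ of $E$ in $\cB_\theta$ satisfies
\[
\deg_\theta I\le\mu\max_J\Im\Big(e^{i(\varphi-\theta)}\sum_{i\in J}\zeta_i\Big).
\]
Moreover $M(E)\le4\mu\max_J|\sum_{i\in J}\zeta_i|$.
\end{lemma}
\begin{proof}
Put $l_i=\Re(e^{-i\theta}Z'(I_i))/\cos(\varphi-\theta)\in[0,\mu]$. The phases of $I_i$ are at most $\varphi$, so $\deg_\theta I\le\sum l_i\Im(e^{i(\varphi-\theta)}\zeta_i)$. The sets $\{i:l_i>s\}$ are among the sets $J$, and integration in $s$ gives the first claim. The phases of $E$ are within $\frac\pi2$ of $\varphi$, so $M(E)\le2|Z(E)|+2\deg_\varphi(\tau_{>\varphi}E)$. This gives the second.
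\end{proof}

\section{The phases of a sheaf}

\subsection{Sampling}
Put $\eps=h^2$. A \emph{cell} is a square $c$ of the lattice $h\Z^2\subset\C$, with center $z_c$. A \emph{window} is a finite union of consecutive columns, each a vertical stack of cells. When we sample an $R$-bounded sheaf, with $R$ an integer, we require that the columns cover $[-R,R]$ and that each of them cover the heights $[-R,R]$.

Choose a direction $\alpha\in(0,\pi)$ for which the numbers $\Re(e^{-i\alpha}z_c)$ are distinct, and list the cells $c_1,\dots,c_p$ in increasing order. Let $f_0$ be a continuous function whose derivative on each column is the height of the bottom of that column. Put
\[
f_i=f_{i-1}+g_{c_i},\qquad \zeta_i=z_{c_{i+1}}-z_{c_i}\quad(0<i<p),
\]
where $g_c$ equals $0$ to the left of $c$, equals $\eps$ to its right, and is linear in between. So the graph of $f_i'$ is the staircase that separates the first $i$ cells from the others. For $\alpha$ near $0$ we get the \emph{column order}. There $\zeta_i=ih$ inside a column, and $\Re\zeta_i=h$ at the vertices between columns. We then take $\zeta_0=\zeta_p=h$; for other directions the two end weights will play no role.

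Make these choices in each variable. The functions $f=t+\sum_jf_{m_j}(x_j)$, $t\in\eps\Z$, ordered pointwise, form a copy of $\Pi$. The \emph{sample} $\rho F$ is the complex of representations $f\mapsto R\Gamma(\{t<f\},F)$. By (F2), its slices at the end vertices vanish. Let $\cD^\circ\subset\cD$ be the subcategory with this property.

\begin{lemma}\label{rotate}
The categories $\cD^\circ$ for different directions are equivalent, compatibly with $q$, with sampling, and with the stability conditions. For real linear forms $l_j$ on $\C$, the sum $\sum_me(E_m)\prod_jl_j(\zeta^j_{m_j})$ is independent of the directions.
\end{lemma}
\begin{proof}
For $f,g\in\Pi$ we have $R\Hom(k_{\{t<f\}},k_{\{t<g\}})=H^*(\R^n,\{f>g\})$. The function $f-g$ is a sum of monotone functions of separate variables, so $\{f>g\}$ is empty or contractible. Hence this group is $k$ if $f\le g$, and zero otherwise. So complexes of representations of $\Pi$ are the same as exact contravariant functors on the stable category generated by the $k_{\{t<f\}}$.

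We increase the direction in one variable. By continuity in the weights, we may first perturb the heights of the points $z_c$, so that the order changes by one transposition at a time. Suppose that $c_i$ and $c_{i+1}$ are exchanged. Then $c_i$ is to the left of $c_{i+1}$, and $\zeta_i$ has the smallest argument of all the weights. The old and new functions at the vertex $i$ are
\[
f_i=\min(f_{i-1}+\eps,f_{i+1}),\qquad \tilde f_i+\eps=\max(f_{i-1}+\eps,f_{i+1}).
\]
By Mayer-Vietoris the generated category does not change, and up to translations there is a triangle $\tilde E_i\to E_{i-1}\oplus E_{i+1}\to E_i$. The new weights are $-\zeta_i$ at $i$ and $\zeta_{i\pm1}+\zeta_i$ at $i\pm1$. This gives the equivalence and the last assertion.

By Remark \ref{rem}(a), it remains to check that the old stability condition has property (1) for the new vertices. An object supported at the new vertex $i$ is supported at the old one, with $E_i=\tilde E_i[1]$, as required. An object supported at the new vertex $i\pm1$ is supported at $\{i,i\pm1\}$, and $E_{i\pm1}\to E_i$ is an isomorphism. It is semistable of the required phase by Lemma \ref{string}, because $\arg\zeta_i\le\arg\zeta_{i\pm1}$. The other vertices are unchanged.
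\end{proof}

\begin{lemma}\label{finite}
Let $F\in\cC$, and use the window $[-R,R]^2$ with the column order. For each $\delta>0$, the morphism $q^\delta$ on $\rho F_h$ factors through objects $X_h\in\cD$ whose masses are bounded as $h\to0$. The family $\rho F$ is isomorphic to a family $E$ in $\cD^\circ$.
\end{lemma}
\begin{proof}
By Lemma \ref{cubes}, it suffices to prove the first claim for a bar over a small cube $Q$. The functions in $\Pi$ are concave on the window, so $\rho(k_Q\boxtimes k_{[a,\infty)})$ equals $k$ when $\max_Qf>a$ and vanishes otherwise. So we may replace $Q$ by a lattice point $x_0$. A bar over $x_0$ is, up to an error $\eps$, an extension of $O(1/\eps)$ bars of length $\eps$. The sample of such a bar is one dimensional for each $m$. In each variable its slices are joined by isomorphisms pointing toward $x_0$. Apply Lemma \ref{string} to the slicewise Harder-Narasimhan factors. The sets $J$ are intervals, so $|\sum_J\zeta_i|\le CR$. By induction on $n$ the mass is at most $(CR)^n\eps$, which proves the claim.

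The degrees of $X_h$ are bounded independently of $\delta$. So the truncations of $\rho F$ outside a fixed range of degrees are negligible. Each remaining cohomology representation is isomorphic to its image under a suitable $q^{o(1)}$, which lies in $\cD^\circ$.
\end{proof}

We call $E$ a \emph{representative} of $F$. Let $\cC^{>\theta}$ and $\cC^{\le\theta}$ consist of the $F$ that have a representative in $\cP(>\theta)$ and in $\cP(\le\theta)$ respectively. By Lemma \ref{rotate} this does not depend on the directions. It does not depend on the windows either. Cells below height $-R$ or above height $R$ come first or last for $\alpha$ near $\frac\pi2$. The corresponding slices vanish by (F2), and Remark \ref{rem}(b) removes them. Extra columns are then removed in the same way, using the column order.

\begin{proposition}\label{trunc}
There are no nonzero morphisms from $\cC^{>\theta}$ to $\cC^{\le\theta}$. Every $F\in\cC$ lies in a triangle $A\to F\to Q$ with $A\in\cC^{>\theta}$ and $Q\in\cC^{\le\theta}$.
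\end{proposition}
\begin{proof}
Use the window $[-R,R]^2$, the column order, and $f_0=-R|x+R|$. Let $\iota$ be the derived left adjoint of $\rho$. It sends the projective representation generated at $f$ to $k_{\{t<f\}}$. An object $E\in\cD^\circ$ has a resolution by finite sums of such projectives. The computation of $R\Hom$ above gives $\rho\iota E=E$, so $\iota$ is fully faithful on $\cD^\circ$.

The stalk of $\iota E$ at $(x,t)$ is the homotopy colimit of $E$ over $\{f:f(x)>t\}$. If $|x_j|\ge R$, the functions at one end vertex of the variable $j$ are cofinal, so the stalk is zero. Hence $\iota E$ is $R$-bounded. The functions at vertices between columns are the cones of (F1). By Lemma \ref{cubes}, an $R$-bounded family with negligible sample is therefore negligible. So $F\cong\iota E$ for a representative $E$, and the first assertion follows.

Take $A=\iota\tau_{>\theta}E$. We must check that its stalks are tame. By (1), simple representations have phases in $[-n\frac\pi2,n\frac\pi2]$, so the degrees stay bounded. The morphism $q^{2\delta}$ on $\tau_{>\theta}E_h$ factors through $\tau_{>\theta}X_h$, which has bounded mass. By \eqref{slices}, each cube of side $\delta$ contains a lattice point at which $\tau_{>\theta}X_h$ has boundedly many bars longer than $\delta$. By (F1), $q^{C\delta}$ on every stalk of $A_h$ factors through boundedly many bars.
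\end{proof}

We say that \emph{the phases of $F$ lie in $[a,b]$} if $F\in\cC^{>a'}\cap\cC^{\le b'}$ for all $a'<a$ and $b'>b$. Lower bounds are preserved by extensions and by $[1]$, and upper bounds by extensions and by $[-1]$. Both are preserved under limits in which the closeness tends to zero, because truncation is functorial and commutes with $q$.

We will need the meaning of the slices for a fixed direction $\alpha$ with $\tan\alpha$ irrational. The staircase $f_i'$ is within $O(h)$ of the line $x+y\tan\alpha=a_i$ through $z_{c_i}$, cut off at the top and bottom of the window. By (F2) the cut-off is irrelevant. So, uniformly in $i$ and up to translation,
\begin{equation}\label{meaning}
E_i\ \text{ is $o(1)$-close to the sample of }\ F\big\langle-\tfrac12\cot\alpha\,(x_j-a_i)^2\big\rangle .
\end{equation}

\subsection{Symplectic invariance}

\begin{lemma}\label{fourier}
The Fourier transform in one variable lowers all phases by $\frac\pi2$.
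\end{lemma}
\begin{proof}
Use the window $[-R,R]^2$. Multiplication by $-i$ carries the order for $\alpha$ slightly above $\frac\pi2$ to the column order, and it carries weights to weights. Put $y_i=-R+i\eps/2R$. Up to constants, the functions $f_i$ of the two orders are within $O(h)$ of
\[
\ell_i(x)=y_i(x+R)\qquad\text{and}\qquad \hat\ell_i(x)=Ry_i-R|x-y_i| .
\]
On $[-R,R]$ these families also increase with $i$ in steps of at most $\eps$, so they give $O(h)$-close samples. The sample of $F$ at $f$ is $R\Hom(k_f,F)[1]$, and here $k_f$ may be restricted to $|x|\le R$. The Fourier transform of the restriction of $k_{\ell_i}$ is $k_{\hat\ell_i}$, naturally in $i$. Since $\cF$ is an equivalence, the two samples agree.
\end{proof}

\begin{lemma}\label{shear}
Let $g$ be a smooth function of one variable with $|g''|\le\eta$. If the phases of $F\in\cC$ lie in $[a,b]$, then those of $F(g(x_j))$ lie in $[a-\eta,b+\eta]$.
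\end{lemma}
\begin{proof}
We may assume that $g'$ is bounded. Use a large window $[-R,R]^2$ and the column order, and number the columns by $r$. For a real sequence $\kappa=(\kappa_r)$, let $\cP_\kappa$ be the stability condition obtained by raising the points $z_c$ in column $r$ by $\kappa_r$. This changes only the weights at the vertices $v_r$ between columns. Approximate $g$ within $O(h)$ by a piecewise linear function with slopes $\kappa^*_r=g'(rh)+O(h)$ in $h\Z$. Adding this function to all $f_i$ gives the functions of another window. So we have to compare $\cP_0$ with $\cP_{\kappa^*}$ on a representative of $F$.
\begin{itemize}
\item[Step 1.] Fix $\eta'>0$ and put $\kappa^\pm_r=g'(rh)\pm\eta'rh$. Along the path $s\kappa^\pm$, inequality \eqref{slice} gives
\[
|\partial_sZ(E)|\le(\eta+\eta')\sum_rh|Z'(E_{v_r})|\le(\eta+\eta')|Z(E)|
\]
for semistable $E$. So phases move by at most $\eta+\eta'$ between $\cP_0$ and $\cP_{\kappa^\pm}$.

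\item[Step 2.] Let $\tilde\kappa_r-\kappa_r=\eta'rh+O(h)$ and let $\tan\theta$ be rational. Let $f:E\to\tilde E$ be a family of morphisms with $E\in\cP_\kappa(>\theta)$ and $\tilde E\in\cP_{\tilde\kappa}(\le\theta)$, where one of $E,\tilde E$ represents $F$. We claim that $f=0$ modulo negligible families.

By Proposition \ref{prod}(2), $f$ is determined by a morphism $H^0E\to H^0\tilde E$ in $\cB_\theta$. Let $I^s$ be the image of $q^sf$. Its degree is nonnegative for $\kappa$ and nonpositive for $\tilde\kappa$. Put $l_r(s)=\Re(e^{-i\theta}Z'(I^s_{v_r}))\ge0$ and $\Lambda(s)=\sum_rl_r(s)$. Subtracting the two degrees and summing the error by parts, we get
\[
\eta'\Lambda(s)\le C\sum_r|l_r(s)-l_{r-1}(s)| .
\]
The maps across a column and back compose to $q^{2Rh}$. Hence $l_{r\pm1}(s)\ge l_r(s+2Rh)$, and the right side is at most $2C(\Lambda(s)-\Lambda(s+2Rh))$. Thus
\[
\Lambda(s+2Rh)\le(1-c\eta')\Lambda(s).
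\]
Fix $\delta>0$. Lemma \ref{finite} and \eqref{slice} give $\Lambda(\delta)\le C_\delta/h$. So $\Lambda(2\delta)$ is exponentially small in $1/h$. But $Z'$ takes values in $h^{n+1}\Z[i]$, so $\Lambda$ takes values in $c_\theta h^{n+1}\Z$. Hence $\Lambda(2\delta)=0$ for small $h$.

The part of $I^{2\delta}$ whose slices have phase $\theta+\frac\pi2$ is a subobject with phases above $\theta$, so it vanishes. It follows that $I^{2\delta}_{v_r}=0$ for all $r$. Then $q^{2Rh}$ kills $I^{2\delta}$, and $q^{3\delta}f=0$. This proves the claim.

\item[Step 3.] Apply Step 2 to the pairs $(\kappa^-,\kappa^*)$ and $(\kappa^*,\kappa^+)$, taking for $f$ the truncation morphisms of $\cP_{\kappa^*}$. It shows that lower bounds on the phases pass from $\kappa^-$ to $\kappa^*$, and upper bounds from $\kappa^+$ to $\kappa^*$. Finally let $\eta'\to0$.\qedhere
\end{itemize}
\end{proof}

\begin{proposition}\label{ham}
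Let $S$ be small, with $\|D^2S\|_\infty\le\eta$. If the phases of $F\in\cC$ lie in $[a,b]$, then those of $\Phi_SF$ lie in $[a-4n\eta,b+4n\eta]$.
\end{proposition}
\begin{proof}
Write $w=(x',y)$ and put
\[
\varphi(c,w)=S(c)+DS(c)\cdot(w-c)-\eta|w-c|^2\le S(w).
\]
For fixed $c$ this is a sum of functions of one variable. So the assertion holds for $\Phi_{\varphi(c,\cdot)}$ by the last two lemmas. Choose a box $K\subset\R^{2n}$ so large that restricting the kernels to $K$ changes neither $\Phi_SF$ nor any $\Phi_{\varphi(c,\cdot)}F$ with $c\in K$.

Triangulate $K$ with mesh $r$. For a simplex $\sigma$ with barycenter $c_\sigma$, put $\varphi_\sigma=\varphi(c_\sigma,\cdot)-Cr\dim\sigma$. We take $C$ so large that $\varphi_\sigma$ increases on $K$ when $\sigma$ is replaced by a face. The simplicial boundary gives a complex with $\bigoplus_{\dim\sigma=d}k_{\varphi_\sigma}$ in degree $-d$, and this complex maps to $k_S$. Its stalk at $(w,t)$ is the chain complex of $K$ relative to the subcomplex $K_t=\{\sigma:\varphi_\sigma(w)>t\}$.

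For $t\ge S(w)$ the subcomplex is empty, and the map is an isomorphism on stalks. Let $t<S(w)$. We have $\partial_c\varphi=(D^2S(c)+2\eta)(w-c)$, so the superlevel sets of $\varphi(\cdot,w)$ are star-shaped about $w$. The inclusion $K_t\subset K_{t-C'r}$ factors through a nonempty one. Hence $q^{C'r}$ kills the cohomology sheaves of the cone of our map, and $q^{C''r}$ kills the cone.

So $\Phi_SF$ is $O(r)$-close to an extension of objects $\Phi_{\varphi_\sigma}F[d]$ with $d\ge0$. Letting $r\to0$ gives the lower bound. For the upper bound use $+\eta|w-c|^2$, the constants $+Cr\dim\sigma$, and the cochain complex, which lies in nonnegative degrees.
\end{proof}

\subsection{Length and charge}
Fix $\Theta$ and a large window. Let $\cA=\cC^{>\Theta-\pi/2}\cap\cC^{\le\Theta+\pi/2}$, which is an abelian category. The \emph{length} of $F\in\cA$ is
\[
\ell(F)=\inf\lim_{h\to0}\Re(e^{-i\Theta}Z(E_h))\in[0,\infty],
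\]
where $E$ ranges over the representatives in $\cP(\Theta-\frac\pi2,\Theta+\frac\pi2]$. Images can be taken for each $h$, so $\ell$ does not increase on passing to subobjects or quotients. By Lemma \ref{finite}, the image of $q^c$ has finite length for every $c>0$.

\begin{lemma}\label{image}
Let $F$ be a family of sheaves, let $S$ be small, and write $C_{a,b}$ for $\Phi_SC_{a,b}F$. Let $0\le\chi\le1$ and $c>0$. Let $S_0\ge0$ be supported in $\{\chi=1\}$, and let $S_1\ge c\chi+S_0$. Suppose that $C_{a,b}\in\cA$ whenever $a\le b$ are among $0,c\chi,S_0,c\chi+S_0,S_1$. Then $C_{0,S_0}(c)$ is a subobject of the image of $q^c$ on $C_{0,S_1}$. In particular it has finite length.
\end{lemma}
\begin{proof}
The natural map $C_{0,c\chi+S_0}\to C_{c,c+S_1}$ factors through $q^c:C_{0,S_1}\to C_{c,c+S_1}$. Looking at the kernels, we see that it also factors as
\[
C_{0,c\chi+S_0}\to C_{c\chi,c\chi+S_0}=C_{c,c+S_0}\to C_{c,c+S_1}.
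\]
The first arrow has its fiber in $\cA$, so it is onto. The second has its cone in $\cA$, so it is injective.
\end{proof}

Fix a small irrational $\gamma_0>0$. For $\gamma\in\{\gamma_0,2\gamma_0\}^n$, the function $S_\gamma=-\frac12\sum\gamma_jy_j^2$ generates the map $x_j\mapsto x_j+\gamma_jy_j$. There are constants $b_\gamma$ with $dz=\sum b_\gamma\Psi_{S_\gamma}^*dx$. Define
\begin{equation}\label{charge}Z(F)=\sum_\gamma b_\gamma\,e(\Phi_{S_\gamma}F)
\end{equation}
when all $|\Phi_{S_\gamma}F|$ are finite. By Lemma \ref{bars}, $Z$ is additive in triangles. Call $F$ \emph{narrow} if its phases lie within $\pi/8$ of $\Theta$.

\begin{proposition}\label{length}
Let $F$ be narrow and of finite length.
\begin{enumerate}
\item Let $F\in\cC^{>a}\cap\cC^{\le b}$, with $a,b$ within $\pi/4$ of $\Theta$. For each $\kappa>0$ there are $\delta>0$ and a representative $E$ in $\cP(a,b]$ such that
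\[
\lim\Re(e^{-i\Theta}Z(E_h))\le\ell(F)+\kappa,\qquad \lim M(\Cone(q^\delta|E_h))\le16\kappa .
\]
\item $|F|\le2\ell(F)$. The charge $Z(F)$ is defined, and $\Re(e^{-i\Theta}Z(F))=\ell(F)$. If the phases of $F$ lie in $[a,b]$, then $Z(F)$ lies in the closed sector with these angles.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a representative that satisfies the first inequality, and truncate it to $(a,b]$. Let $K$ and $K'$ be the kernel and cokernel of $q^\delta$ on $E_h$, and put $l=\Re(e^{-i\Theta}Z(K))$. For some $\delta>0$ we have $\lim l\le2\kappa$. Otherwise the image of a suitable $q^{o(1)}$ would be a representative that contradicts the definition of $\ell(F)$. Now $Z(K)=Z(K')$, the phases of $K$ are at most $\Theta+\frac\pi4$, and those of $K'$ are at least $\Theta-\frac\pi4$. Hence $|\deg_\Theta K|\le l$, and $M(K),M(K')\le4l$. This proves (1).

For (2), use the directions $\tan\alpha_j=\gamma_j$ and the forms $l_j=x+\gamma_jy$. Put $w_m=\prod l_j(\zeta^j_{m_j})\ge0$. By \eqref{slices} and (1),
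\[
\lim\sum_mw_m|E_m|\le C(\ell(F)+\kappa),\qquad \lim\sum_mw_m\sum_{\text{bars of }E_m}\min(\lambda,\delta)\le C\kappa .
\]
By \eqref{meaning} and (F4), the $E_m$ approximate the stalks of $\Phi_{S_\gamma}F$, and the $w_m$ are the weights of a Riemann sum. By tameness and the stability theorem, the sums $\sum(\lambda-\delta)_+$ and $\sum(-1)^d(\lambda-\delta)_+$ converge uniformly to continuous functions. We may let $\delta\to0$, and we obtain
\[
|\Phi_{S_\gamma}F|<\infty,\qquad \Big|e(\Phi_{S_\gamma}F)-\lim\sum_mw_me(E_m)\Big|\le C\kappa .
\]
By multilinearity and Lemma \ref{rotate}, $|Z(F)-\lim Z(E_h)|\le C\kappa$. The same argument in the column order gives $|F|\le\lim M(E_h)\le2(\ell(F)+\kappa)$. Let $\kappa\to0$.
\end{proof}

\subsection{The phases of a graph}

\begin{proposition}\label{graph}
Let $u_0\le u_1$ be smooth and equal outside a compact set, and put $u_s=(1-s)u_0+su_1$. Then the phases of $[u_0,u_1)$ lie between the minimum and the maximum of $\vartheta(D^2u_s(x))$ over $s\in[0,1]$ and $x\in\spt(u_1-u_0)$.
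\end{proposition}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial.
\begin{itemize}
\item[Step 1.] For a symmetric matrix $P$, put $u_P=\frac12Px\cdot x$. Consider the \emph{thin slabs} $[u_P,u_P+g)$, where $0\le g\in C_c^\infty$ and $\|D^2g\|_\infty\to0$. Let $[\theta^-(P),\theta^+(P)]$ be the smallest interval that contains their phases in the limit. By Proposition \ref{ham}, $\theta^\pm$ are Lipschitz in $P$. By a partition of unity and a subdivision in $s$, the slab $[u_0,u_1)$ is an extension of objects $C(v)$. Here $C$ is a thin slab for some $P=D^2u_s(x)$, and $\|D^2v\|_\infty$ is as small as we like. So it suffices to prove that $\theta^\pm(P)=\vartheta(P)$.

Let $P=cI$ with $c>0$, and take directions with $0<-\cot\alpha<c$. By \eqref{meaning} and (F4), a thin slab has a representative in degree zero. It is an extension of simple representations, so its phases are at least $n(\alpha-\frac\pi2)>0$. For $c<0$ and $0<\cot\alpha<-c$, the representative is in degree $n$, and the phases are at most $n(\alpha+\frac\pi2)-n\pi<0$. Hence $\theta^\pm(0)=0$.

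Let $P'$ be $P$ without its last row and column, and put $\varphi_0=\vartheta(P')$. By interlacing, $\beta=\frac\pi2-|\vartheta(P)-\varphi_0|>0$. By connectedness, it now suffices to prove $\theta^\pm(P)=\vartheta(P)$ under the assumption $|\theta^\pm(P)-\vartheta(P)|<\beta/100$. We take $\Theta=\vartheta(P)$. Then thin slabs are narrow, and they have finite length by Lemma \ref{image}.

\item[Step 2.] Slice a thin slab $C$ in the last variable. In the column order, the slices between columns are slabs with Hessians near $P'$. In a direction $\alpha$ with $P_{nn}+\cot\alpha\ne0$, they are by (F4) slabs with Hessians near
\[
P_\alpha=P'-\frac{b\otimes b}{P_{nn}+\cot\alpha},\qquad b=(P_{jn})_{j<n},
\]
shifted by $[-1]$ if the denominator is negative. Accordingly put $\varphi_\alpha=\vartheta(P_\alpha)$ or $\vartheta(P_\alpha)-\pi$, so that $\varphi_0-\pi\le\varphi_\alpha\le\varphi_0$. By induction, the slices have phases near $\varphi_0$ and $\varphi_\alpha$ respectively, modulo negligible families. This is uniform in the vertex, since any choice of vertices converges along the ultrafilter.

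If $\alpha=\theta'-\varphi+\frac\pi2$, then for all $X,Y\in\C$
\begin{equation}\label{two}
\sin\alpha\,\Im\big(e^{-i\theta'}(X+iY)\big)=\Im(e^{-i\varphi}X)+\Re\big(e^{-i\theta'}(X\cos\alpha+Y\sin\alpha)\big).
\end{equation}
Fix $\vartheta(P)-\beta/50<\theta<\theta'<\vartheta(P)$. Apply \eqref{two} to the values of $dz_1\wedge\dots\wedge dz_{n-1}\wedge dx_n$ and $dz_1\wedge\dots\wedge dz_{n-1}\wedge dy_n$ on the graph of $P$. Then $X$, $X+iY$ and $X\cos\alpha+Y\sin\alpha$ have arguments $\varphi_0$, $\vartheta(P)$ and $\varphi_\alpha$. For $\varphi$ slightly below $\varphi_0$, the last term of \eqref{two} is therefore positive, and $\varphi_\alpha>\theta'-\frac\pi2$. Fix such a $\varphi$, with $\tan\alpha$ irrational.

\item[Step 3.] Let $A\to C\to Q$ be the truncation at $\theta$ of a sufficiently thin slab. Let $E$ be the representative of $Q$ in $\cP(\vartheta(P)-\beta/20,\theta]$ given by Proposition \ref{length}(1). Apply Remark \ref{rem}(c) to the slices of the triangle $C\to Q\to A[1]$. Modulo negligible families, the slices of $E$ between columns have phases in $(\varphi,\varphi+\pi)$, and those in the direction $\alpha$ have phases in $(\theta'-\frac\pi2,\theta'+\frac\pi2)$. The upper bounds hold exactly.

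In either order, let $I_i$ be the truncation of $E_i$ below the lower bound. By Remark \ref{rem}(c), its phases lie in a fixed interval of length at most $\pi-\beta/2$. It is killed by $q^\delta$ for small $h$. So, in a heart centered at that interval, $I_i(\delta)$ is a quotient of $H^0\Cone(q^\delta|E_i)$. Hence $M'(I_i)\le C_\beta M'(\Cone(q^\delta|E_i))$. By \eqref{slice}, the weighted sum of the $M'(I_i)$ is at most $C\kappa$.

Now apply \eqref{two} to $X=\sum\Re\zeta_i\,Z'(E_i)$ and $Y=\sum\Im\zeta_i\,Z'(E_i)$. By Lemma \ref{rotate}, we may compute the first term on the right in the column order and the second in the direction $\alpha$. Both are at least $-C\kappa$. The left side is at most $-c\,\ell(Q)$ in the limit, because the phases of $E$ are at most $\theta<\theta'$. Letting $\kappa\to0$ gives $\ell(Q)=0$, so $Q=0$. Hence $\theta^-(P)\ge\vartheta(P)$.

For the upper bound take $\theta>\theta'>\vartheta(P)$ and $\varphi>\varphi_0$, and argue with $A$ and the triangle $Q[-1]\to A\to C$. The two intervals become $(\varphi-\pi,\varphi)$ and $(\theta'-\frac{3\pi}2,\theta'-\frac\pi2)$. The negligible parts are now subobjects of $H^{-1}$ of the cones, and all signs in \eqref{two} are reversed.\qedhere
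\end{itemize}
\end{proof}

\section{The special Lagrangian current}

\subsection{Intersection numbers}
For $F\in\cC$ we define a compact set $L(F)\subset\C^n$. A point is outside $L(F)$ if it has a neighborhood $O$ such that $C_{0,S}F=0$ for all $0\le S\in C_c^\infty(O)$ of sufficiently small $C^2$ norm. In a triangle, each of the three sets lies in the union of the other two. Conjugating \eqref{slab} gives $L(\Phi_SF)=\Psi_SL(F)$. By iteration this also holds for any compactly supported $S$ that depends only on $x'$ or only on $y$. Moreover $L(C_{0,S}F)\subset\spt S$, since $S*S'=S+S'$ and $C_{S,S+S'}=C_{0,S'}$ when the supports are disjoint.

Write $L=L(F)$ and $\Gamma_\psi=\{x=D\psi(y)\}$. Since $\cF F$ is supported over a bounded set of $y$, the functions $\psi$ below can be cut off far away.

\begin{lemma}\label{local}
Let $\psi\le\psi'$ be smooth. If $\Gamma_{(1-s)\psi+s\psi'}$ misses $L$ over $\spt(\psi'-\psi)$ for all $s\in[0,1]$, then $V(\psi,\psi')=0$.
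\end{lemma}
\begin{proof}
Cover these pieces of graphs by finitely many neighborhoods $O$ as above. By a partition of unity in $y$ and a subdivision in $s$, it suffices to treat an increment $g$ that has small support and is tiny in $C^2$. Then $V(\psi,\psi+g)$ is the stalk at $0$ of $C_{0,S}\Phi_\psi F$, where $S=\chi(x')g(y)$ and $\chi$ is a cut-off at $0$. After conjugation by $\Phi_\psi$, the function $S$ is supported in one of the sets $O$.
\end{proof}

Let $D\subset\R^n_y$ be bounded and open, and suppose that $\Gamma_\psi$ misses $L$ over $\partial D$. Choose a cut-off $\chi$ in $D$ that equals $1$ near the points of $\Gamma_\psi\cap L$ over $D$. For small $s>0$, the family $G_s=V(\psi,\psi+s\chi)$ is independent of $\chi$ by Lemma \ref{local}. Its bars have length at most $s$.

\begin{lemma}\label{degree}
For $0<\lambda<s$, the bars of $G_s$ of length $\lambda$ have signed count $\sum(-1)^d=0$. The signed count $\deg(\psi,D)$ of the bars of length $s$ is independent of $s$, is additive in $D$, and vanishes if there is no intersection. It is invariant under smooth homotopies of $(\psi,D)$ that avoid $L$ over $\partial D$.
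\end{lemma}
\begin{proof}
Consider the total fiber of the square formed by $V$ at $\psi$, $\psi+s\chi$, $\psi+s'\chi'$ and $\psi+s\chi+s'\chi'$. If $\chi'=1$ on $\spt\chi$, it is the fiber of $q^{s'}$ on $G_s$. If $\chi=1$ on $\spt\chi'$, it is the fiber of $q^s$ on $G_{s'}$. By Lemma \ref{local} the two are isomorphic. Let $n_s(\lambda)$ be the signed count in question, with $\lambda<\min(s,s')$. Compare the signed sums of the left endpoints of the bars of length $\lambda$ in the two fibers. By the proof of Lemma \ref{bars}, this gives $s'n_s(\lambda)=s\,n_{s'}(\lambda)$. Taking $s'/s$ irrational, we get $n_s(\lambda)=0$.

So $\deg(\psi,D)$ is the signed count of the bars longer than any $\lambda\in(0,s)$. By the stability theorem it is locally constant in $(\psi,s)$. The other properties are immediate.
\end{proof}

\subsection{Construction of the current}

\begin{proposition}\label{current}
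Let $F\in\cC$ and let $U\subset\C^n$ be bounded and open. Suppose that, for $0\le S_1\le S_2$ in $C_c^\infty(U)$,
\begin{equation}\label{free}
\text{the phases of }C_{S_1,S_2}F\text{ tend to }\Theta\text{ as }\|D^2S_1\|_\infty+\|D^2S_2\|_\infty\to0 .
\end{equation}
Then there is a unique special Lagrangian cycle $T$ of phase $\Theta$ in $U$ such that
\begin{equation}\label{char}
T(H\,\Psi_S^*dx)=\lim_{s\downarrow0}\frac1s\,e(\Phi_SC_{0,sH}F)
\end{equation}
for all $0\le H\in C_c^\infty(U)$ and all small $S$. Its support is $L(F)\cap U$.
\end{proposition}

\begin{proof}
By \eqref{free}, Proposition \ref{ham} and Lemma \ref{image}, all the objects $\Phi_SC_{S_1,S_2}F$ with small $S,S_1,S_2$ are narrow and have finite length. By Proposition \ref{length}, $\ell$ is additive on them.
\begin{itemize}
\item[Step 1.] We bound the number of bars. Fix a compact set $K\subset U$. We claim that
\begin{equation}\label{count}
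\int\#(\Phi_SC_{0,S_1}F)_x\,dx\le C
\end{equation}
for all small $S_1\ge0$ supported in $K$, where $C$ is independent of $S_1$ and locally bounded in $S$.

Write $C_{a,b}$ for $\Phi_SC_{a,b}F$. Take cut-offs in $U$ with $\chi=1$ on $K$ and $\chi'=1$ on $\spt\chi$. Fix a small $s_0$ and let $\delta=s_0/p$ with $p\in\mathbb N$. Then $C_{0,s_0\chi'}$ has a filtration by slabs, $p$ of which are translates of $C_{0,\delta\chi}$. Hence $\ell(C_{0,\delta\chi})\le C\delta$, with $C=\ell(C_{0,s_0\chi'})/s_0$. This constant is locally bounded in $S$ by Lemma \ref{image}, since $q^c$ on an object factors through $q^{c/2}$ on any object that is $\frac c4$-close to it.

Next, $C_{\delta\chi,S_1+\delta\chi}=C_{0,S_1}(\delta)$. By additivity, $\ell(C_{S_1,S_1+\delta\chi})=\ell(C_{0,\delta\chi})$. Also the cone of $q^\delta$ on $C_{0,S_1}$ equals the cone of $C_{0,\delta\chi}\to C_{S_1,S_1+\delta\chi}$. By Proposition \ref{length} and Lemma \ref{bars}, $\int\sum\min(\lambda,\delta)\,dx\le C\delta$. Dividing by $\delta$ and letting $\delta\to0$ gives \eqref{count}.

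\item[Step 2.] We bound the size of $L$. Let $z_0\in L$ and $B_r(z_0)\subset K$. Let $\chi$ be a standard cut-off for this ball, and put $S_1=\eta r^2\chi$ with $\eta$ small and fixed. By the definition of $L$, there is a tiny $S_0$ supported near $z_0$ with $C_{0,S_0}F\ne0$. By Lemma \ref{image}, $q^c\ne0$ on $C_{0,S_1}F$ for $c=\eta r^2/2$. By \eqref{long}, some stalk has a bar of length at least $c/(n+2)$.

The stalk at $x'$ is $V(x'\cdot y,\ x'\cdot y+S_1(x',y))$, and it involves only $|y-y_0|\le r$. So, up to translation, the stalks at $x'$ and $x''$ are $Cr|x'-x''|$-close. The bar therefore persists over a ball of radius $c'r$. For disjoint balls we add the functions $S_1$, and the slab splits as a direct sum. By \eqref{count},
\begin{equation}\label{pack}
\sum r_i^n\le C\quad\text{for all disjoint families of balls }B_{r_i}(z_i)\subset K\text{ with }z_i\in L .
\end{equation}

Thus $L\cap U$ has locally finite $\mathcal H^n$ measure. Split it into a countably rectifiable part $L_r$ and a purely unrectifiable part $L_u$. We claim that for almost every $z_0\in L_r$ there is an $n$-plane $P$ with
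\begin{equation}\label{tangent}
\operatorname{dist}(z,z_0+P)=o(|z-z_0|)\quad\text{for }z\in L .
\end{equation}
Otherwise there are a compact $C^1$ submanifold $\Sigma$, a number $\mu>0$, and a compact set $Y\subset L\cap\Sigma$ of positive measure with the following property. Each $z_0\in Y$ is a limit of points $z\in L$ with $\operatorname{dist}(z,\Sigma)\ge\mu|z-z_0|$. Vitali's lemma gives finitely many disjoint balls $B_{\mu|z-z_0|/2}(z)$ with $\sum r_i^n\ge c(Y,\mu)$. They are at a positive distance from $\Sigma$, and can be taken as close to it as we like. Repeating this at smaller and smaller scales contradicts \eqref{pack}.

\item[Step 3.] We define the multiplicity. Suppose that \eqref{tangent} holds, take $z_0=0$, and orient $P$. For a symmetric matrix $A$, let $\Delta(A)$ be the determinant of $x-Ay$ on $P$. Let $\Gamma_\psi$ pass through $0$ with $D^2\psi(0)=A$ and $\Delta(A)\ne0$. Then $0$ is an isolated intersection point. By homotopy invariance, its local degree $i(A)$ depends only on $A$. We claim that
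\[
\mathfrak m(z_0)=i(A)\operatorname{sign}\Delta(A)
\]
is independent of $A$. If $\Delta\equiv0$ we put $\mathfrak m(z_0)=0$.

It suffices to compare $A$ with $A+s\,v\otimes v$. Let $\xi\in P$ solve $(x-Ay)(\xi)=v$, and put $b=v\cdot y(\xi)$. Then $\Delta(A+s\,v\otimes v)=(1-sb)\Delta(A)$. If $sb<1$, the straight homotopy is transversal. If $sb>1$, consider $\psi_a=\frac12Ay\cdot y+g(v\cdot y-a)$, where $g'$ is a slight smoothing of $w\mapsto sw_+$. The points of $\Gamma_{\psi_a}\cap P$ correspond to the solutions of $w=bg'(w-a)$, and they stay bounded for $|a|\le1$. There are none for $a=-1$. For $a=1$ there are two, with Hessians $A$ and $A+s\,v\otimes v$. Shrink this picture toward $0$, so that \eqref{tangent} applies. Sliding each intersection point along $P$ to $0$, we get $i(A)+i(A+s\,v\otimes v)=0$. This proves the claim.

The function $\mathfrak m$ is measurable and integer valued. We define $T$ as integration over $L_r$ with multiplicity $\mathfrak m$. Its integrability is proved below.

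\item[Step 4.] Let $S_s$, $0\le s\le1$, be an increasing piecewise smooth family of small functions supported in $K$, with $S_0=0$. Define $H_s\ge0$ by $H_s(x'+\partial_yS_s,y)=\partial_sS_s(x',y)$. We claim that
\begin{equation}\label{formula}
e(\Phi_SC_{0,S_1}F)=\int_0^1T\big(H_s\,(\Psi_S\Psi_{S_s})^*dx\big)\,ds .
\end{equation}

Put $\psi_s=x'\cdot y+(S*S_s)(x',y)$. Then $\Gamma_{\psi_s}$ is the preimage of $\{x=x'\}$ under $\Psi_S\Psi_{S_s}$, and $\partial_s\psi_s$ is the restriction of $H_s$ to it. By Hovila's theorem \cite{Ho}, a purely unrectifiable set of finite $\mathcal H^n$ measure in $\C^n$ has a null projection on almost every Lagrangian plane. Replace $\Psi_S$ by $g\Psi_S$ for a generic $g\in U(n)$ near the identity. By Fubini's theorem and the area formula, for almost every $(s,x')$ the graph $\Gamma_{\psi_s}$ meets $L$ near $K$ in finitely many points $z$. At each of them \eqref{tangent} holds and the intersection is transversal. Let $i(z)$ be the local degrees.

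Put $\mathcal E(s)=e(V(\psi_0,\psi_s))$ and $n(s)=\#V(\psi_0,\psi_s)$. By \eqref{count}, for almost every $x'$ the function $n$ is integrable and $n(1)<\infty$. By Lemma \ref{bars},
\[
|\mathcal E(s)-\mathcal E(s')|\le C|s-s'|\,(n(s)+n(s')).
\]
So the difference quotients of $\mathcal E$ are uniformly integrable, and $\mathcal E$ agrees on $\{n<\infty\}$ with an absolutely continuous function.

For almost every $s$ we can compute its derivative along a sequence $\delta\downarrow0$ with $n(s+\delta)=n(s)$. Approximate $\partial_s\psi_s$ within $\mu/2$ by a function $\tilde H\ge0$ that equals $H_s(z)$ near each intersection point $z$. Then $V(\psi_s,\psi_{s+\delta})$ has at most $2n(s)$ bars and is $\mu\delta$-close to $V(\psi_s,\psi_s+\delta\tilde H)$. By Lemma \ref{local}, the latter is the direct sum of the families $G_{\delta H_s(z)}$. Match the bars, and apply Lemma \ref{degree} to the sum $\sum(-1)^d(\lambda-2\mu\delta)_+$. This gives
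\[
\Big|\frac{\mathcal E(s+\delta)-\mathcal E(s)}\delta-\sum_zi(z)(H_s(z)-2\mu)_+\Big|\le8\mu\,n(s).
\]
Letting $\mu\to0$, we obtain
\[
\mathcal E'(s)=\sum_zi(z)H_s(z),\qquad \sum_{H_s(z)>0}|i(z)|\le2n(s).
\]

Integrate in $(s,x')$ and use the area formula. The inequality, applied for enough $g$, shows that $T(\beta)$ is an absolutely convergent integral for every compactly supported primitive form $\beta$. The identity gives \eqref{formula} for almost every $g$. Both sides are continuous in $g$, the left side by \eqref{count} and the stability theorem. So \eqref{formula} holds, and \eqref{char} follows.

\item[Step 5.] We show that $T$ is a Lagrangian cycle. Let $H,G\ge0$ be in $C_c^\infty(U)$, and let $\phi_H^s$ be the flow of $X_H=(-H_y,H_x)$. Apply \eqref{formula} to the two paths from the identity to $\phi_H^s\phi_G^t$ along the sides of the parameter rectangle. Along them the function $H_s$ of Step 4 is $G$ in the $t$ direction, and $H\circ\phi_G^t$ in the $s$ direction. The two right sides agree. Their mixed derivative at $s=t=0$ gives
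\begin{equation}\label{closed}
T\big(G\,\mathcal L_{X_H}\beta\big)=T\big(X_G(H)\,\beta+H\,\mathcal L_{X_G}\beta\big).
\end{equation}
By linearity this holds for all $H,G\in C_c^\infty(U)$ and all constant primitive $\beta$.

The identity is scale invariant. So it holds for the tangent plane $P$ at almost every point where $\mathfrak m\ne0$, and there $\beta|_P\ne0$ for some $\beta$. Take $H=\chi l_1$ and $G=\chi l_2$, where $l_1,l_2$ are linear functions that vanish on $P$. We get $X_{l_2}(l_1)=0$. Hence $P$ is Lagrangian, and $T$ has locally finite mass by Step 4.

Taking $G=1$ near $\spt H$ in \eqref{closed} gives $T(\mathcal L_{X_H}\beta)=0$. Taking $G$ equal to a linear function $l$ there, with $v=X_l$, gives $T(l\mathcal L_{X_H}\beta)=T(v(H)\beta)$. Applying the first identity to $lH$, we find
\[
T\big(v(H)\beta+dl\wedge\iota_{X_H}\beta+dH\wedge\iota_v\beta\big)=0 .
\]
Contracting $\omega\wedge\beta=0$ with $v$ and $X_H$ shows that $v(H)\beta+dl\wedge\iota_{X_H}\beta=dH\wedge\iota_v\beta$ on Lagrangian planes. Therefore $T(dH\wedge\iota_v\beta)=0$. The forms $\iota_v\beta$ and the multiples of $\omega$ span the constant $(n-1)$-forms. Hence $\partial T=0$ in $U$.

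\item[Step 6.] By \eqref{charge} and \eqref{char}, $T(H\,dz)=\lim s^{-1}Z(C_{0,sH}F)$. By \eqref{free} and Proposition \ref{length}, this lies in $e^{i\Theta}[0,\infty)$ for every $H\ge0$. So $T$ is special Lagrangian of phase $\Theta$. A Lagrangian current is determined by its values on primitive forms, which gives uniqueness. If $T$ vanishes on a ball, then \eqref{formula} gives $\ell(C_{0,S_1}F)=0$ for $S_1$ supported there, and so $C_{0,S_1}F=0$. Hence $\spt T=L\cap U$.\qedhere
\end{itemize}
\end{proof}

\section{The Dirichlet problem}

\subsection{Proof of Theorem \ref{main2}}
\begin{proof}
By the strong maximum principle and Hopf's lemma, either $\underline u\equiv\overline u$, or $\underline u<\overline u$ in $\Omega$ and $D\underline u\ne D\overline u$ on $\partial\Omega$. In the first case we take the graph of $D\underline u$. In the second case, extend both functions to $\R^n$ so that $\underline u>\overline u$ outside $\overline\Omega$ and $\underline u=-\overline u=|x|^2$ far away.
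\begin{itemize}
\item[Step 1.] Let $W=[\underline u,\overline u)\in\cC$. The set $\ms(W)$ consists of $N$ and the two gradient graphs over $\Omega$. By Proposition \ref{trunc}, there is a triangle
\[
A\to W\to Q,\qquad A\in\cC^{>\Theta},\quad Q\in\cC^{\le\Theta}.
\]
Let all three be $R$-bounded. Choose an affine function $w$ with $w>\overline u$ on $\overline\Omega$ and $|Dw|>10nR$. Then $W$ is a subsheaf of $W'=[\underline u,w)\in\cC$. Let $W''=W'/W$, and let $B$ be the cone of $A\to W'$. We have triangles
\begin{equation}\label{tri}
W'\to B\to A[1],\qquad Q\to B\to W''.
\end{equation}
Put $U_1=\Omega\times\{|y|<|Dw|\}$, and let $U_2$ be a very large ball with $\ms(W)$ removed. Their union is that ball with $N$ removed.

\item[Step 2.] Write $C$ for $C_{S_1,S_2}$, and let $\|D^2S_i\|_\infty\le\eta$. By \eqref{slab} and Proposition \ref{ham}, the phases of $CA[1]$ are at least $\Theta-4n\eta$, and those of $CQ$ are at most $\Theta+4n\eta$.

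If the $S_i$ are supported in $U_2$, then $CW=0$ and $CA[1]\cong CQ$. So $A[1]$ satisfies \eqref{free} in $U_2$.

Suppose that the $S_i$ are supported in $U_1$. The sheaves $W'$ and $W''$ differ from $k_{\underline u}$ and $k_{\overline u}$ by sheaves whose sets $\ms$ miss $U_1$. Hence $CW'\cong Ck_{\underline u}$ and $CW''\cong Ck_{\overline u}$. By (F4), these are slabs between functions that agree outside a compact subset of $\Omega$ and are $O(\eta)$-close in $C^2$ to $\underline u$ and $\overline u$ respectively. By Proposition \ref{graph}, the phases of $CW'$ are at least $\Theta-O(\eta)$, and those of $CW''$ are at most $\Theta+O(\eta)$. By \eqref{tri}, $B$ satisfies \eqref{free} in $U_1$.

For supports in $U_1\cap U_2$ we have $CW'=0$, so $CB\cong CA[1]$. By uniqueness, the two cycles given by Proposition \ref{current} agree there. They vanish outside $[-R,R]^{2n}$. So they define a special Lagrangian cycle $T$ in $\C^n\setminus N$ with bounded support. It is stationary, and the convex hull property places its support in the convex hull of $N$.

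\item[Step 3.] We compute the degree. Let $0\le g\in C_c^\infty(\Omega)$ and $H=g(x)\chi(y)$, where $\chi$ is a cut-off in $\{|y|<|Dw|\}$ that equals $1$ near $[-R,R]^n$. Let $B'$ be the cone of $A\to k_{\underline u}$. It has the same slabs in $U_1$ as $B$. For small $s$, the map $\Phi_{sH}G\to G(sg)$ is an isomorphism for $G=A$ and for $G=k_{\underline u}$, and hence for $G=B'$. So
\begin{equation}\label{fiber}
(C_{0,sH}B)_x\ \text{ is the fiber of }q^{sg(x)}\text{ on }B'_x .
\end{equation}
The stalk $B'_x$ consists of finite bars and one infinite bar, of degree zero. The finite bars contribute cancelling pairs to \eqref{fiber}, and the infinite bar contributes one bar of length $sg(x)$ in degree zero. By \eqref{char}, $T(g\,dx)=\int g\,dx$. For $g$ supported outside $\overline\Omega$, the same argument applies to $A[1]$, which has no infinite bar, and gives $T(g\,dx)=0$.

\item[Step 4.] It remains to prove (3). Remove from $\Omega$ the projection of the singular set of $T$ and the critical values of the projection on the regular set. By Almgren's and Sard's theorems, this is a relatively closed null set. Near any other point $x_0$, the cycle $T$ is a finite sum of disjoint graphs of $Du_k$. The calibration gives $\vartheta(D^2u_k)=\Theta+d_k\pi$, and the orientation of the $k$th sheet has sign $(-1)^{d_k}$. By Step 3, $\sum(-1)^{d_k}m_k=1$.

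Take $g=1$ near $x_0$, with small support, and let $\chi_k(y)$ be cut-offs around the separate sheets. Put $C_k=C_{0,sg\chi_k}B$. Since $L(B)\cap U_1=\spt T\cap U_1$, Lemma \ref{local} shows that \eqref{fiber} at $x_0$ is the direct sum of the $(C_k)_{x_0}$. So one of them has a bar in degree zero. Fix this $k$, and put $F=C_k(-u_k)$, with $u_k$ extended smoothly. Over a neighborhood of $x_0$, the set $L(F)$ lies in $\{y=0\}$.

We claim that $F$ is constant near $x_0$. Take $x_0=0$ and $K=[-r,r]^n$ with $r$ small. For the family $F$, integration in $y$ as in (F4) identifies the restriction map $R\Gamma(K,F)\to F_x$ with $V(-r|y|_1)\to V(x\cdot y)$, for $x\in K$. These two functions of $y$ can be approximated uniformly by ordered smooth functions that agree near $y=0$ and have gradients of size $O(r)$. By Lemma \ref{local}, the restriction map is an isomorphism. By Lemma \ref{cubes}, so is $k_K\boxtimes R\Gamma(K,F)\to F|_K$. This proves the claim.

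Let $[a,b)$ be the bar of degree zero; its endpoints may depend on $h$. Over $K$, the slab $[u_k+a,u_k+b)$ is a direct summand of $C_k$. For a tiny bump function $v\ge0$ supported inside $K$, we get two nonzero morphisms in $\cC$,
\[
[u_k+a,\ u_k+a+v)\to C_k\qquad\text{and}\qquad C_k\to[u_k+b-v,\ u_k+b).
\]
By Proposition \ref{graph}, both slabs have phases close to $\Theta+d_k\pi$. The phases of $C_k$ are close to $\Theta$. By Proposition \ref{trunc}, the first morphism forces $d_k\le0$ and the second forces $d_k\ge0$. Hence $d_k=0$.\qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
\begin{proof}
Extend $\phi$ smoothly to $\overline\Omega$, and let $\varrho$ be a uniformly convex defining function of $\Omega$. For large $\Lambda$, the functions $\underline u=\phi+\Lambda\varrho$ and $\overline u=\phi-\Lambda\varrho$ satisfy the hypotheses of Theorem \ref{main2}, and $N\subset N_\phi$. Restrict the resulting cycle to $\Omega\times\R^n$. It has properties (2) and (3). Every point of $\partial\Omega$ is an extreme point of $\overline\Omega$, and the fibers of $N$ are segments. So the convex hull of $N$ meets $\partial\Omega\times\R^n$ only in $N$, which gives (1).
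\end{proof}

\end{document}
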